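\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
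\newcommand{\dU}{\dot{\mathbf U}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\bub}{\mathsf{p}}
\newcommand{\la}{\lambda}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Hochschild homology of categorified quantum groups]{Current superalgebras, Macdonald polynomials and the Hochschild homology of categorified quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Hochschild homology, in all degrees, of the categorified quantum groups of type ADE and of their cyclotomic quotients. The Hochschild complex of the categorified quantum group is a formal dg algebra, whose homology is the idempotented enveloping algebra of the current superalgebra $\g[z,\theta]$. The Hochschild complex of the cyclotomic KLR algebra $R^\la$ is the derived Weyl module of highest weight $\la$. It follows that $\HH_*(R^\la)$ has a Hodge decomposition whose Euler characteristic is the Macdonald polynomial $P_\la(q,t)$.
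\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Grothendieck group of a linear category $\C$ sees only its objects. The trace of $\C$ sees endomorphisms too, but it is only the bottom homology group of the {\bf Hochschild complex} $C(\C)$. In this paper we compute the whole complex for the categorified quantum groups of finite simply-laced type and for their simple 2-representations.

Let $\g$ be a complex simple Lie algebra of type ADE. Let $\U$ be its categorified quantum group over $\CC$, with 2-morphisms of all degrees allowed, and let $R^\la$ be the cyclotomic KLR algebra of a dominant weight $\la$. Beliakova, Habiro, Lauda and Webster \cite{BHLW} showed that $\HH_0(\U)$ is the idempotented enveloping algebra of the current algebra $\g[z]$, and that $\HH_0(R^\la)$ is the local Weyl module $W(\la)$. The second statement is also due to Shan, Varagnolo and Vasserot \cite{SVV}; see \cite{HMSW} for recent work on the dual problem of centers.

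It is pointed out in \cite{BHLW} that the trace is only part of the Hochschild homology. The higher groups vanish if only 2-morphisms of degree zero are allowed \cite{BHLZ,BHLW}. Otherwise they do not: already $\CC[y]/(y^2)$ is a block of some $R^\la$, and it has homology in every degree.

The higher groups are governed by the {\bf current superalgebra}
\[
\g[z,\theta]=\g\otimes\CC[z,\theta],
\]
where $\theta$ is an odd variable of homological degree $1$. Horizontal composition makes $C(\U)$ a dg algebra, which acts on the Hochschild complex of every 2-representation.

\begin{itheorem}\label{thmA}
The dg algebra $C(\U)$ is quasi-isomorphic to $\dU(\g[z,\theta])$ with zero differential. In particular $\HH_*(\U)\cong\dU(\g[z,\theta])$, and the Hochschild complex of any 2-representation is a dg module over $\g[z,\theta]$.
\end{itheorem}

Khoroshkin \cite{Kh} observed that the Macdonald pairing is the Euler form on modules over $\g[z,\theta]$, and he used this to define complexes whose Euler characteristics are Macdonald polynomials; see also \cite{FGT,KKM}. We use a complex $\DD(\la)$ of this kind, the {\bf derived Weyl module}. It is characterized by a universal property, and it is built from Chevalley--Eilenberg complexes by a recursion which is finite in each degree (Proposition \ref{prop:weyl}).

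\begin{itheorem}\label{thmB}
For every dominant weight $\la$, the Hochschild complex $C(R^\la)$ is quasi-isomorphic to $\DD(\la)$ as a dg module over $\g[z,\theta]$.
\end{itheorem}

The complex $\DD(\la)$ has an extra grading, which counts powers of $\theta$. For a commutative algebra, the corresponding grading on Hochschild homology is the Hodge decomposition. A noncommutative algebra has no such decomposition in general, but Theorem \ref{thmB} provides one for $R^\la$. Below, the subscript $\xi$ is a weight and $d$ is the internal degree, normalized so that a dot has degree $1$.

\begin{itheorem}\label{thmC}
There is a decomposition $\HH_n(R^\la)=\bigoplus_p\HH_n^{(p)}(R^\la)$ into graded $\g[z]$-submodules such that
\[
\sum_{n,p,d,\xi}(-1)^n\dim\HH_n^{(p)}(R^\la)_{\xi,d}\;q^{d-p}\,t^p\,e^\xi=P_\la(q,t),
\]
where $P_\la(q,t)$ is the Macdonald polynomial of the root system of $\g$.
\end{itheorem}

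The two decategorifications compared in \cite{BHLW} are thus two specializations of one invariant. The polynomial $P_\la(q,q)$ is the Weyl character, which is the character of the Grothendieck group. The polynomial $P_\la(q,0)$ is the character of $W(\la)$ \cite{CI}, which is the trace. Since $R^\la$ is a symmetric algebra, its Hochschild cohomology is determined as well.

The closest precedent for Theorem \ref{thmA} concerns Soergel bimodules. Their Hochschild homology was computed by Gorsky, Hogancamp and Wedrich \cite{GHW}, who conjectured formality. Ho and Li \cite{HL} proved the conjecture using character sheaves. Our proof is algebraic and treats all ADE types at once. We twist the trace by the flow of a vector field on the line, extending the grading twist of \cite{BPW}. For a generic vector field, the twisted trace acts through a tensor product of quantum groups, one for each zero. Drinfeld's isomorphism $U_\hbar(\g)\cong U(\g)[[\hbar]]$ identifies these with enveloping algebras. We show that this identification stays regular as the vector field tends to zero, and formality follows.

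For Theorem \ref{thmB} we verify the universal property by induction on homological degree. The induction starts from the results of \cite{BHLW}. Its step compares $R^\la$ with Webster's tensor product algebra for two very large weights.

Our arguments use finite type and characteristic zero, and we make no claim outside this setting. The decomposition in Theorem \ref{thmC} is constructed from a choice of Drinfeld's isomorphism.

Sections \ref{sec:trace}--\ref{sec:U} collect what we need about Hochschild complexes, current superalgebras and categorified quantum groups. Theorem \ref{thmA} is proved in Section \ref{sec:hom}. Section \ref{sec:vanish} proves a vanishing theorem for general 2-representations, and Section \ref{sec:results} deduces Theorems \ref{thmB} and \ref{thmC}.

\section{The derived trace}\label{sec:trace}

\subsection{Hochschild complexes}
Categories are small, $\CC$-linear and enriched in $\frac12\mathbb Z$-graded vector spaces. The word \emph{degree} refers to this internal grading, unless we say \emph{homological degree}. For a bimodule $M$ over $\C$, the Hochschild complex $C(\C;M)$ comes from the simplicial vector space
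\[
C_n(\C;M)=\bigoplus_{c_0,\dots,c_n}M(c_n,c_0)\otimes\C(c_0,c_1)\otimes\cdots\otimes\C(c_{n-1},c_n).
\]
We put $C(\C)=C(\C;\C)$. We use Morita invariance, the K\"unneth formula, the Hochschild--Kostant--Rosenberg theorem, and the following standard facts \cite{Ke,Lo}.
\begin{itemize}
\item[(H1)] A bimodule which defines a functor between perfect derived categories induces a map on $\HH_*$. These maps respect composition and K\"unneth isomorphisms, and are additive in short exact sequences of bimodules.
\item[(H2)] $\HH_*$ is additive in semiorthogonal decompositions. If the ideal $\J$ generated by a full subcategory $\C'\subset\C$ is projective as a one-sided module, there is an exact triangle $C(\C')\to C(\C)\to C(\C/\J)$.
\end{itemize}

Call a graded algebra \emph{positive} if it is graded Morita equivalent to a nonnegatively graded algebra with finite-dimensional components and degree zero part $\CC^k$. The Hochschild homology of a positive algebra is nonnegatively graded and finite-dimensional in each degree. Its degree zero part is $K_0\otimes\CC$, placed in homological degree $0$.

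\subsection{2-categories}
Let $\U$ be a strict linear 2-category whose 1-morphisms $u$ have biadjoints $u^*$. We call its objects \emph{weights}. Horizontal composition makes the sum of the simplicial vector spaces $C_\bullet(\U(\xi,\xi'))$ a simplicial algebra with idempotents $1_\xi$. The shuffle product turns it into a dg algebra
\[
\cH=C(\U).
\]
Connes' operator $\mathsf B$ is a derivation of $H_*(\cH)$ \cite[\S4.3]{Lo}, and it kills the classes of identity 2-morphisms.

We take all 2-representations $\C=(\C_\xi)$ to be strict, which loses no generality. A \emph{weight of $\C$} is a $\xi$ such that $\C_\xi$ has a nonzero morphism. A \emph{quotient} of $\C$ is a quotient by a $\U$-stable ideal.

\subsection{Equivariant bimodules}
Let $\C,\D$ be 2-representations. An \emph{equivariant $(\C,\D)$-bimodule} $X$ consists of a $(\C_\xi,\D_\xi)$-bimodule for each $\xi$, together with maps
\[
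\U(u,u')\otimes X(c,d)\to X(uc,u'd).
\]
These maps must be associative and unital for horizontal composition, and satisfy the interchange law with vertical composition. The diagonal bimodule $\C$ is the basic example. Equivariant bimodules form an abelian category. Biadjointness gives natural isomorphisms
\begin{equation}\label{eq:adj}
X(uc,d)\cong X(c,u^*d),\qquad X(c,ud)\cong X(u^*c,d).
\end{equation}
The functor $M\mapsto C(\C;M)$ is exact, and sends equivariant $(\C,\C)$-bimodules to dg $\cH$-modules.

\begin{lem}\label{lem:rotate}
There is a dg algebra $\cH^{(2)}$ with two quasi-isomorphisms $\cH^{(2)}\to\cH$ which agree on $H_0$ and have the following property. Let $X$ be an equivariant $(\C,\D)$-bimodule and $Y$ an equivariant $(\D,\C)$-bimodule. Then there is a dg $\cH^{(2)}$-module $W$ with two filtrations, finite in each homological degree, whose subquotients are quasi-isomorphic to
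\[
C(\C;\Tor_j^{\D}(X,Y))[j]\quad\text{and}\quad C(\D;\Tor_j^{\C}(Y,X))[j]\qquad(j\ge0),
\]
pulled back along the first and the second quasi-isomorphism respectively.
\end{lem}

\begin{proof}
Let $W_{a,b}$ be the space of cyclic tensors consisting of $a$ composable morphisms of $\C$, an element of $X$, then $b$ composable morphisms of $\D$, and an element of $Y$. This is a bisimplicial vector space. The same construction with $\C,\D,X,Y$ all equal to $\U$ is a bisimplicial algebra, which acts on it. Let $W$ and $\cH^{(2)}$ be the total complexes, with shuffle products in both directions.

In the $b$-direction we have bar constructions. The homology of $\cH^{(2)}$ in this direction is $\cH$, placed in $b=0$, which gives the first quasi-isomorphism. The homology of $W$ in this direction is $C(\C;\Tor_b^\D(X,Y))$, and the action of $\cH^{(2)}$ makes the Tor groups equivariant. The canonical truncations $\tau_{\ge j}W$ in the $b$-direction are submodules, and they form the first filtration. The $a$-direction gives the second. The two maps agree on $H_0$ because $fg$ and $gf$ have the same trace.
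\end{proof}

\section{The current superalgebra}\label{sec:current}

\subsection{Definitions}
Fix $\g=\n^-\oplus\h\oplus\n^+$ of type ADE, with Cartan matrix $(a_{ij})$ and Chevalley generators $e_i,f_i,h_i$. We write $V(\la)$ for the simple module of highest weight $\la$, $\le$ for the dominance order, and $w_0$ for the longest element of the Weyl group.

Let $A=\CC[z,\theta]$ be the algebra of differential forms on the line, with $\theta=dz$ and with zero differential. Both variables have degree $1$, and $\theta$ has homological degree $1$. Put
\[
A_+=(z,\theta),\qquad \fl=\g\otimes A,\qquad \fl_+=\g\otimes A_+ .
\]
The idempotented enveloping algebra is $\dU(\fl)=\dU(\g)\ltimes U(\fl_+)$. By a dg module we mean a graded dg module over $\dU(\fl)$.

The algebra $A$ also has the \emph{Hodge grading}, in which $z$ has weight $0$ and $\theta$ has weight $1$. A dg module is \emph{Hodge graded} if it has a compatible additional grading, preserved by the differential.

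For a dg module $N$, put
\[
\LL N=\dU(\g)\otimes^{L}_{\dU(\fl)}N .
\]
This is the Chevalley--Eilenberg complex $\ext\fl_+\otimes N$, where the exterior algebra is taken in the super sense. Suppose that $H_*N$ is bounded below in homological degree and locally finite over $\g$. There is a $\g$-equivariant spectral sequence
\begin{equation}\label{eq:ss}
E^2_{j,m}=H_j(\fl_+;H_*N)_m\ \Longrightarrow\ H_{j+m}(\LL N).
\end{equation}
Here $m$ is the homological degree contributed by $\theta$ and by $H_*N$. Thus $H_*(\LL N)$ is locally finite, and
\[
\sT_n^\mu(N)=\Hom_\g(V(\mu),H_n(\LL N))
\]
is a homological functor of such $N$.

\subsection{Derived Weyl modules}
Consider two conditions on a dg module $N$.
\begin{itemize}
\item[(W1)] $H_*N$ is nonnegatively graded and finite-dimensional in each degree. In degree $0$ it is $V(\la)$, placed in homological degree $0$. In positive degrees its constituents are $V(\mu)$ with $\mu<\la$.
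\item[(W2)] $\sT^\mu_*(N)=0$ for all dominant $\mu<\la$.
\end{itemize}
The next two propositions are a form of Khoroshkin's construction \cite{Kh}. We include proofs because we need uniqueness among modules which have no Hodge grading.

\begin{prop}\label{prop:weyl}
There is a Hodge graded dg module $\DD(\la)$ satisfying {\rm(W1)} and {\rm(W2)}. Every dg module satisfying these conditions is quasi-isomorphic to it.
\end{prop}

\begin{proof}
We construct Hodge graded modules $M_d$, finite-dimensional in each degree, which satisfy (W1), and which satisfy (W2) in degrees $\le d$. Put $M_0=V(\la)$. Given $M_{d-1}$, take the degree $d$ part of $\LL M_{d-1}$, and let $Q_d$ be the sum of its isotypic components of types $\mu<\la$. Let $\fl_+$ act on $Q_d$ by zero. Adjunction gives a morphism $M_{d-1}\to Q_d$, defined on the Chevalley--Eilenberg resolution of $M_{d-1}$. Let $M_d$ be its homotopy fiber. The complex $\LL Q_d$ equals $Q_d$ in degree $d$ and vanishes in lower degrees, so $M_d$ has the required properties. Homology stabilizes in each degree, and we let $\DD(\la)$ be the homotopy limit.

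Now let $N$ satisfy (W1) and (W2). We have
\[
\RHom(N,Q_d)=\RHom_{\dU(\g)}((\LL N)_d,Q_d)=0,
\]
because these two complexes have finite-dimensional homology and no central character in common. So the projection $N\to V(\la)$ lifts to a morphism $N\to\DD(\la)$. The cone satisfies (W2), and its homology lies in positive degrees and has only constituents $V(\mu)$ with $\mu<\la$. In the lowest degree where the cone has homology, $\LL$ does not change that homology. Hence the cone is acyclic.
\end{proof}

The \emph{Euler characteristic} of a Hodge graded complex is obtained by counting a homology class of homological degree $n$, Hodge weight $p$, degree $d$ and weight $\xi$ as $(-1)^nq^{d-p}t^pe^\xi$.

\begin{prop}\label{prop:mac}
The Euler characteristic of $\DD(\la)$ is $P_\la(q,t)$.
\end{prop}

\begin{proof}
Let $s_\mu$ be the character of $V(\mu)$. Recall from \cite{Mac} that $P_\la$ lies in $s_\la+\operatorname{span}\{s_\mu:\mu<\la\}$ and is orthogonal to all $s_\mu$ with $\mu<\la$, for the constant term pairing with weight function
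\[
\prod_{\alpha\text{ a root}}\frac{(e^\alpha;q)_\infty}{(te^\alpha;q)_\infty}.
\]
These properties determine $P_\la$ over $\mathbb Q[[q,t]]$, since the $s_\mu$ are orthogonal at $q=t=0$.

The Euler characteristic of $\DD(\la)$ has the first property by (W1). Applying $\LL$ multiplies it by $\prod_\xi(qe^\xi;q)_\infty/(te^\xi;q)_\infty$, where $\xi$ runs over the weights of $\g$ with multiplicity. Weyl's formula for multiplicities contributes the further factor $\prod_\alpha(1-e^\alpha)$. The product is the weight function above, times an invertible scalar. So (W2) gives the second property.
\end{proof}

\subsection{The quantum group}
Let $U_\hbar(\g)$ be the Drinfeld--Jimbo algebra over $\CC[[\hbar]]$, with generators $E_i,F_i,h_i$ and quantum parameter $e^{\hbar/2}$. Let $U_{\le m}$ be the PBW filtration of $U(\g)$, and put
\[
\fA=\prod_{k\ge0}\hbar^k\,U_{\le k+1}\ \subset\ U(\g)[[\hbar]].
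\]
Then $[\fA,\fA]\subset\fA$ and $\hbar\,\fA\fA\subset\fA$. The following estimate belongs to the circle of ideas of the quantum duality principle \cite{Ga}.

\begin{lem}\label{lem:drinfeld}
There is an isomorphism $\phi\colon U_\hbar(\g)\to U(\g)[[\hbar]]$, equal to the identity on $\h$ and modulo $\hbar$, such that $\phi(E_i),\phi(F_i)\in\fA$.
\end{lem}

\begin{proof}
An isomorphism with the first two properties exists by \cite{Dr}. Suppose that for some $k\ge1$
\[
\phi(E_i)\equiv X_i+\hbar^kP_i,\qquad\phi(F_i)\equiv Y_i+\hbar^kP_i'\pmod{\hbar^{k+1}}
\]
with weight vectors $X_i,Y_i\in\fA$. The defining relations of $U_\hbar(\g)$, evaluated on $X_i$ and $Y_i$, take values in $\fA$. Indeed, the quantum integer $[h_i]$ lies in $\fA$, and a quantum Serre expression is an iterated commutator plus an element of $\hbar^2\fA\fA\fA$.

Take the coefficient of $\hbar^k$ in each relation. We find that $e_i\mapsto P_i$, $f_i\mapsto P'_i$, $h_i\mapsto0$ respects Serre's presentation, and so defines a derivation $\g\to U(\g)/U_{\le k+1}$. By Whitehead's lemma it is the commutator with an element $u$ of weight zero. After conjugating $\phi$ by $\exp(\pm\hbar^ku)$ we have $P_i,P_i'\in U_{\le k+1}$. These corrections converge as $k\to\infty$.
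\end{proof}

\section{Categorified quantum groups}\label{sec:U}

\subsection{The 2-category}
From now on $\U$ is the 2-category $\U^*_Q(\g)$ of \cite[\S4]{BHLW}, with its grading halved. We take $Q_{ij}(u,v)=\pm(u-v)$ for adjacent nodes and $Q_{ij}=1$ for nonadjacent ones. By Morita invariance we may take the 1-morphisms to be just the words in the $\E_i$ and $\F_i$. We write $y$ for a dot and $\tau_{ij}$ for a crossing; their degrees are $1$ and $-a_{ij}/2$. Diagrams on the $\F_i$ form the KLR algebra $R=\bigoplus_\beta R_\beta$, and diagrams on the $\E_i$ form a second copy $R'$.

The algebra $Z=\End(1_\xi)$ is freely generated by the power sum bubbles $\bub_{i,k}$, $k\ge1$. Sliding $\bub_{i,k}$ from the left of an $\F_j$-strand to its right adds $-a_{ij}y^k$. By \cite[Theorem B]{BHLW},
\begin{equation}\label{eq:HH0}
\HH_0(\U)\cong\dU(\g[z]).
\end{equation}
Here $e_i\otimes z^k$ and $f_i\otimes z^k$ correspond to $y^k$ on $\E_i$ and on $\F_i$, and $h_i\otimes z^k$ corresponds to $\bub_{i,k}$.

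\subsection{Cyclotomic quotients}
Let $\check\V(\la)$ be the quotient of the 2-representation $\U1_\la$ by the identities of the $\E_i1_\la$. It is zero unless $\la$ is dominant. Let $\V(\la)$ be its further quotient by the endomorphisms of $1_\la$ of positive degree. These are Morita equivalent to the deformed cyclotomic quotient $\check R^\la$ and to $R^\la$. Their traces are the global and local Weyl modules \cite[Theorem A and \S7]{BHLW}. In particular, both traces are generated by a highest weight vector.

The algebra $R_\beta$ is positive \cite{VV,Ro2}. Hence so are $R^\la$ and $\check R^\la$, whose summands are quotients of $R_\beta$ and of a positively graded polynomial extension of it.

The graded Grothendieck group of $R^\la$ is the simple module of highest weight $\la$ over the quantum group \cite{KK,We1}. Induction acts by $F_i$. Its right adjoint, restriction, acts by an element $\tilde E_i=e^{\hbar(\pm h_i+c)/2}E_i$, with a sign and an integer $c$ that depend only on conventions. By Lemma \ref{lem:drinfeld}, $\phi(\tilde E_i)\in\fA$.

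\subsection{Triangular decomposition}

\begin{prop}\label{prop:size}
In each weight, degree and homological degree, $\HH_*(R)$ has the same finite dimension as $U(\n^-\otimes A)$. The same holds for $R'$ and $\n^+$.
\end{prop}

\begin{proof}
The algebra $R_\beta$ is affine quasi-hereditary \cite{BKM}, \cite[\S10]{Kl}. Its standard modules give a semiorthogonal decomposition of its perfect derived category, indexed by the expressions $\beta=\sum m_\alpha\alpha$ as a sum of positive roots. The corresponding piece is the perfect derived category of $\bigotimes_\alpha\CC[z_1,\dots,z_{m_\alpha}]^{S_{m_\alpha}}$. The Hochschild homology of $\CC[z_1,\dots,z_m]^{S_m}$ is its algebra of differential forms, which is $\operatorname{Sym}^m(A)$ by Solomon's theorem on invariant forms. Now apply (H2) and the PBW theorem.
\end{proof}

\begin{prop}\label{prop:triangular}
For each weight $\xi$, multiplication is an isomorphism
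\[
\HH_*(R)\otimes\HH_*(R')\otimes\HH_*(Z)\to\HH_*(\U)1_\xi .
\]
\end{prop}

\begin{proof}
By the commutation relations, $\U1_\xi$ is Morita equivalent to its full subcategory $\mathcal A$ on the words $\F_{\mathbf i}\E_{\mathbf j}1_\xi$. Let $\J_m$ be the ideal generated by the words of length $\le m$. Let $\mathcal R_m$ be the part of $R\otimes R'\otimes Z$ with $m$ strands.

By the basis theorem \cite{KL,We2}, the morphisms of $\mathcal A$ have a basis consisting of the composites of a dotted cap diagram, a basis element of some $\mathcal R_m$, and a dotted cup diagram; compare \cite{Br2}. The elements with at most $m$ through strands span $\J_m$. To see this by induction on $m$, compose two basis elements with at most $m$ through strands, and expand the part between their outer cap and cup diagrams in the basis. Each term either factors through a word of length $<m$ or is again a basis element.

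It follows that the full subcategory of $\mathcal A/\J_{m-1}$ on the words of length $m$ is $\mathcal R_m$. It also follows that $\J_m/\J_{m-1}$ is a direct sum of representable $\mathcal A/\J_{m-1}$-modules, indexed by dotted cap diagrams. Restrict to the full subcategory $\mathcal A'$ of words of length at most some fixed bound. By (H2) we have triangles
\[
C(\mathcal R_m)\to C(\mathcal A'/\J_{m-1})\to C(\mathcal A'/\J_m).
\]
The first map lifts to $C(\mathcal A')$, because $\mathcal R_m$ maps to $\mathcal A'$. Descending induction on $m$ shows that $\bigoplus_mC(\mathcal R_m)\to C(\mathcal A')$ is a quasi-isomorphism, where $m$ runs up to the bound. Now let the bound go to infinity.
\end{proof}

\subsection{Vector fields}
The KLR relations do not depend on the coordinate on the line. To be precise, let $w(y)$ be a new coordinate such that $D=(w(y_1)-w(y_2))/(y_1-y_2)$ is unipotent. Then
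\begin{equation}\label{eq:coord}
y\mapsto w(y),\qquad\tau_{ij}\mapsto D^{-a_{ij}/2}\,\tau_{ij}
\end{equation}
preserves the KLR relations. This is a universal identity, so we may check it after inverting the differences of the dots. Then
\[
\tau_{ii}=\pm(y_1-y_2)^{-1}(\pi_{ii}-1),\qquad \tau_{ij}=\pm(y_1-y_2)^{m_{ij}}\pi_{ij}\quad(i\neq j),
\]
where $m_{ij}+m_{ji}=-a_{ij}$ and the $\pi_{ij}$ are transpositions. The substitution \eqref{eq:coord} is induced by $y\mapsto w(y)$ and $\pi_{ij}\mapsto D^{(m_{ji}-m_{ij})/2}\pi_{ij}$, which preserves the Coxeter relations.

The following derivations are a version of the Witt algebra action of \cite{GL}.

\begin{lem}\label{lem:witt}
Let $\Bbbk$ be a commutative $\CC$-algebra and $v\in\Bbbk[z]$. There is a derivation $L_v$ of $\Bbbk\otimes\U$, for both compositions, which kills the unit and counit of the adjunction $(\F_i,\E_i)$ and is given on $\F$-strands by
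\[
L_v(y)=v(y),\qquad L_v(\tau_{ij})=-\frac{a_{ij}}2\,\frac{v(y_1)-v(y_2)}{y_1-y_2}\,\tau_{ij}.
\]
\end{lem}

\begin{proof}
By \cite{Br1}, $\U$ is generated by the KLR generators and this one adjunction, subject to the KLR relations and the invertibility of certain matrices of 2-morphisms. Apply \eqref{eq:coord} to $w=y+\epsilon v(y)$, where $\epsilon^2=0$. The matrices change by multiples of $\epsilon$, so they stay invertible. We obtain an automorphism $1+\epsilon L_v$.
\end{proof}

\section{A homomorphism to the current superalgebra}\label{sec:hom}

\subsection{Twisted traces}
Suppose that $v\in z\Bbbk[z]$ has nilpotent coefficients. Then $\sigma=\exp L_v$ is a strict automorphism of $\Bbbk\otimes\U$ which fixes all 1-morphisms. Let $\cH_\Bbbk$ be the Hochschild complex over $\Bbbk$ with coefficients in the diagonal bimodule, twisted on one side by $\sigma$. It is again a dg algebra. It is free as a $\Bbbk$-module, and its formation commutes with base change. Its zeroth homology is the twisted trace
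\[
\Tr_\Bbbk=\bigoplus_u\Bbbk\otimes\End(u)\Big/\big(fg-\sigma(g)f\big).
\]
For $g\in\Bbbk[z]$, let $\mathsf E_i(g)$ and $\mathsf F_i(g)$ be the classes of $g(y)$ on $\E_i$ and on $\F_i$. By \eqref{eq:HH0} and Nakayama's lemma, these generate $\Tr_\Bbbk$.

On the Lie side, give $\Bbbk[z,\theta]$ the differential $\theta\mapsto-v$, and put
\[
\tilde U_\Bbbk=\dU(\g\otimes\Bbbk[z,\theta]),\qquad U_\Bbbk=H_0(\tilde U_\Bbbk)=\dU(\g\otimes\Bbbk[z]/(v)).
\]
Enveloping algebras are taken over $\Bbbk$, and the idempotents refer to $\h\otimes1$. These definitions make sense without the nilpotence assumption. Write $v=z\bar v$. The PBW theorem, which needs no flatness in characteristic zero, gives
\begin{equation}\label{eq:pbw}
U_\Bbbk=\dU(\g)\otimes\bigoplus_{m\ge0}\Big(\g^{\otimes m}\otimes z_1\cdots z_m\cdot\Bbbk[z_1,\dots,z_m]/(\bar v(z_1),\dots,\bar v(z_m))\Big)^{S_m}.
\end{equation}
The same formula holds for $\tilde U_\Bbbk$, with the quotient replaced by the Koszul complex.

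The universal case is $v=\sum_{k\ge1}c_kz^k$. We give $c_k$ degree $1-k$, Hodge weight $1$ and \emph{order} $k$. Let $S^{(r)}$ be the quotient of $\CC[c_1,c_2,\dots]$ by the monomials of order $>r$. Over $S^{(r)}$ the series $v$ is a polynomial with nilpotent coefficients, and $\sigma$ has degree $0$. The algebras $\tilde U_{S^{(r)}}$ and $U_{S^{(r)}}$ are Hodge graded, whereas $\sigma$ does not preserve the Hodge grading.

\begin{lem}\label{lem:regular}
Let $\bar v=c_1+c_2z+\dots+c_\ell z^{\ell-1}$. If $m\le\ell$, then $\bar v(z_1),\dots,\bar v(z_m)$ is a regular sequence in $\CC[c_1,\dots,c_\ell,z_1,\dots,z_m]$. If $m<\ell$, the quotient is torsion free over $\CC[c_1,\dots,c_\ell]$.
\end{lem}

\begin{proof}
Stratify the zero locus by the pattern of coincidences among the $z_a$. A stratum with $j$ distinct values is a vector bundle of rank $\ell-j$ over an irreducible base of dimension $j$. So the zero locus has dimension $\ell$, and the sequence is regular. In particular the quotient has no embedded primes. If $m<\ell$, every stratum dominates the space of coefficients, which proves the second claim.
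\end{proof}

\subsection{A generic vector field}
Let $\ell\ge3$, $\zeta_1=0$ and $\FF=\CC(\zeta_2,\dots,\zeta_\ell)$. In this subsection we take
\begin{equation}\label{eq:generic}
\Bbbk=\FF[s]/(s^{r+1}),\qquad v=s\prod_{a=1}^\ell(z-\zeta_a),\qquad\hbar_a=v'(\zeta_a).
\end{equation}
For $x\in U(\g)[[\hbar]]$, let $x^{[a]}$ be the element of $\Bbbk\otimes U(\g)^{\otimes\ell}$ obtained by putting $x$ in the $a$th factor and setting $\hbar=\hbar_a$.

\begin{lem}\label{lem:generic}
For any dominant weights $\la_1,\dots,\la_\ell$, the algebra $\Tr_\Bbbk$ acts on $\Bbbk\otimes V(\la_1)\otimes\dots\otimes V(\la_\ell)$ so that $1_\xi$ is the projection to total weight $\xi$ and
\[
\mathsf F_i(g)\mapsto\sum_ag(\zeta_a)\,\phi(F_i)^{[a]},\qquad\mathsf E_i(g)\mapsto\sum_ag(\zeta_a)\,\phi(\tilde E_i)^{[a]}.
\]
\end{lem}

\begin{proof}
Put $\la=\sum\la_a$. Let $\V$ be the quotient of $\FF\otimes\check\V(\la)$ by the endomorphisms $\prod_a(y-\zeta_a)^{\langle h_i,\la_a\rangle}$ of the objects $\F_i1_\la$. It is Morita equivalent to the cyclotomic KLR algebra defined by these polynomials. The derivation $L=L_{\prod_a(z-\zeta_a)}$ preserves the defining ideal, so it acts on $\V$, and $\sigma=\exp(sL)$.

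The structure of $\V$ is well known; see \cite[2.28]{We3} and \cite[\S7.2]{BHLW}. The dots have eigenvalues $\zeta_a$, and they split the functors as $\F_i=\bigoplus_a\F_i^{[a]}$ and $\E_i=\bigoplus_a\E_i^{[a]}$. For $a\ne b$, the crossing gives an isomorphism $\F_i^{[a]}\F_j^{[b]}\cong\F_j^{[b]}\F_i^{[a]}$. The words in the $\F_i^{[a]}$ which are sorted by $a$ generate $\V$, and their endomorphism algebra is $\FF\otimes\bigotimes_aR^{\la_a}$. Its $a$th factor is generated by the nilpotent elements $y-\zeta_a$ and the crossings within the $a$th group.

Put $\kappa_a=\prod_{b\ne a}(\zeta_a-\zeta_b)$, so that $\hbar_a=s\kappa_a$. The $\kappa_a$ are linearly independent over $\mathbb Q$: if all the $\zeta_b$ with $b\neq a$ are specialized to one value different from $\zeta_a$, only $\kappa_a$ survives. Choose a power series $w_a=(y-\zeta_a)+\cdots$ with $L(w_a)=\kappa_aw_a$, and change the generators of the $a$th factor by \eqref{eq:coord}. By Lemma \ref{lem:witt}, $L$ multiplies the new crossing $\tau_{ij}$ by $-\kappa_aa_{ij}/2$. Therefore $L$ acts on an element of $\bigotimes_aR^{\la_a}$ of multidegree $(d_a)$ by the scalar $\sum\kappa_ad_a$, and its eigenspaces recover the multigrading.

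On a crossing between two different groups, $L$ acts as multiplication by a power series in $w_a,w_b$ with no constant term. After multiplying by a unit, this isomorphism is therefore killed by $L$. The idempotents defining $\F_i^{[a]}$ and $\E_i^{[a]}$ are killed by $L$, and so is the adjunction. Hence $L$ makes $\V$ a multigraded category, in which $\F_i^{[a]}$ is induction in the $a$th factor and $\E_i^{[a]}$ is its right adjoint.

The automorphism $\sigma$ acts in multidegree $(d_a)$ by $\exp(\sum\hbar_ad_a)$. So the twisted trace of $\Bbbk\otimes_\FF\V$, which is a $\Tr_\Bbbk$-module, is multigraded. By positivity it vanishes unless all $d_a\ge0$. Its part of multidegree zero is the graded Grothendieck group of $\bigotimes_aR^{\la_a}$, with the $a$th quantum parameter specialized to $e^{\pm\hbar_a/2}$.

On $\F_i^{[a]}$ and $\E_i^{[a]}$, the endomorphism $g(y)$ is $g(\zeta_a)$ plus terms of positive multidegree. Hence the quotient of the twisted trace by its parts of nonzero multidegree is a $\Tr_\Bbbk$-module. On it, $\mathsf F_i(g)$ and $\mathsf E_i(g)$ act by the sums over $a$ of $g(\zeta_a)$ times $F_i$ and $\tilde E_i$ in the $a$th factor. Finally, $\phi$ identifies the quantum simple modules with the $V(\la_a)[[\hbar]]$.
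\end{proof}

\subsection{Regularity}
The formulas in Lemma \ref{lem:generic} use the zeros of $v$. We now rewrite them in terms of its coefficients.

Let $x\in\fA$ have nonzero weight. Write $x=\sum_{k\ge0}\sum_{m=1}^{k+1}\hbar^kx_{k,m}$, where $x_{k,m}$ is a symmetric tensor in $\g^{\otimes m}$. For any $(\Bbbk,v)$ with nilpotent coefficients and any $g\in\Bbbk[z]$, put
\begin{equation}\label{eq:res}
\langle x,g\rangle=\sum_{k,m}x_{k,m}\otimes\Res\frac{g(u)\,v'(u)^{k+1-m}\,v(u)^{m-1}}{(u-z_1)\cdots(u-z_m)}\,du .
\end{equation}
Here $\Res$ is the sum of the residues at the finite poles, which is a symmetric polynomial in $z_1,\dots,z_m$. We multiply out the tensors to get an element of $U_\Bbbk1_\xi$ for each $\xi$. The exponent $k+1-m$ is nonnegative precisely because $x\in\fA$. In the universal case, for homogeneous $g\in\CC[z]$, the $k$th term has Hodge weight $k$ and the same degree as $g$. The term with $k=0$ is $x_{0,1}\otimes g$.

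In the situation \eqref{eq:generic}, evaluation at the zeros gives a map from $U_\Bbbk$ to the idempotented form of $\Bbbk\otimes U(\g)^{\otimes\ell}$, and
\begin{equation}\label{eq:eval}
\langle x,g\rangle\mapsto\sum_ag(\zeta_a)\,x^{[a]}.
\end{equation}
Indeed, substitute zeros of $v$ for $z_1,\dots,z_m$. If they are not all equal, the factor $v(u)^{m-1}$ cancels all poles. If they all equal $\zeta_a$, the residue is $g(\zeta_a)\hbar_a^k$.

\begin{prop}\label{prop:theta}
For each $r$ there is a graded $S^{(r)}$-algebra homomorphism $\Theta\colon\Tr_{S^{(r)}}\to U_{S^{(r)}}$ which fixes the idempotents and satisfies
\[
\Theta(\mathsf F_i(g))=\langle\phi(F_i),g\rangle,\qquad\Theta(\mathsf E_i(g))=\langle\phi(\tilde E_i),g\rangle .
\]
These homomorphisms are compatible as $r$ varies.
\end{prop}

\begin{proof}
Let $P$ be a relation of degree $d$ among the generators $\mathsf E_i(z^k)$, $\mathsf F_i(z^k)$ and $1_\xi$ of $\Tr_{S^{(r)}}$. We must show that the proposed images satisfy it. Choose $\ell>\max(2,r,d+r)$, and put
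\[
S=\CC[c_1,\dots,c_\ell],\qquad S'=S/(c_1,\dots,c_\ell)^{r+1}.
\]
Since $\Tr_{S^{(r)}}=\Tr_{S'}\otimes_{S'}S^{(r)}$, we can lift $P$ to a relation $P'$ of degree $d$ in $\Tr_{S'}$. Substituting the proposed images into $P'$ gives an element $\sum_{p\le r}u_p$ of $U_{S'}$. We regard $u_p$ as an element of $U_S$ of Hodge weight $p$.

Specialize to \eqref{eq:generic}. By Lemma \ref{lem:generic} and \eqref{eq:eval}, the element $\sum u_p$ acts by zero on every $\Bbbk\otimes V(\la_1)\otimes\dots\otimes V(\la_\ell)$. These modules are jointly faithful for $U(\g)^{\otimes\ell}$, made idempotented with respect to the total weight. This is because they are jointly faithful in each multiweight, and the integral multiweights with a given sum are Zariski dense among all those with that sum. The Hodge weight becomes the power of $s$, so each $u_p$ evaluates to zero.

The map $S\to\FF[s]$ is injective, and evaluation at the zeros of $v$ becomes an isomorphism over $\FF(s)$. Hence each $u_p$ is an $S$-torsion element of $U_S$. By Lemma \ref{lem:regular}, it lies in the summands of \eqref{eq:pbw} with $m\ge\ell$. An element of degree $d$ in such a summand has coefficients of degree at most $d-\ell$. These have order at least $\ell-d>r$, so they vanish in $S^{(r)}$.
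\end{proof}

\subsection{Formality}
The dots give maps from $A=\HH_*(\CC[y])$ to $\HH_*(\U)$. Write $\mathsf E_i(g)$ and $\mathsf F_i(g)$ for the images of $g\in A$. The following is a precise form of Theorem \ref{thmA}.

\begin{thm}\label{thm:formal}
There is a zigzag of quasi-isomorphisms of graded dg algebras between $\cH$ and $\dU(\fl)$. On homology it fixes the idempotents and sends
\[
\mathsf E_i(g)\mapsto e_i\otimes g,\quad\mathsf F_i(g)\mapsto f_i\otimes g,\quad\bub_{i,k}\mapsto h_i\otimes z^k,\quad d\bub_{i,k}\mapsto h_i\otimes d(z^k).
\]
\end{thm}

\begin{proof}
\emph{Step 1: the zigzag.} Consider the Koszul dg algebra $\CC[c_k,\epsilon_k:k\ge1]$. Here $\epsilon_k$ is odd, has homological degree $1$ and boundary $c_k$, and has the same degree, Hodge weight and order as $c_k$. Let $\sK^{(r)}$ be its quotient by the monomials of order $>r$. All its components of positive order are acyclic. With tensor products over $S^{(r)}$, we have dg algebra maps
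\begin{equation}\label{eq:zigzag}
\cH\longleftarrow\cH_{S^{(r)}}\otimes\sK^{(r)}\xrightarrow{\ \Theta\ }U_{S^{(r)}}\otimes\sK^{(r)}\longleftarrow\tilde U_{S^{(r)}}\otimes\sK^{(r)}\longrightarrow\dU(\fl).
\end{equation}
The second map first projects $\cH_{S^{(r)}}$ to $\Tr_{S^{(r)}}$. The outer maps are quasi-isomorphisms, as one sees by filtering by order. Take the inverse limit over $r$ in each degree and for each pair of weights. The transition maps are surjective, so the outer maps remain quasi-isomorphisms.

\emph{Step 2: the third map becomes a quasi-isomorphism.} In a fixed degree, the limit is a product over the Hodge weight and the index $m$ of \eqref{eq:pbw}. Fix these two indices. Up to tensoring with a fixed vector space and taking $S_m$-invariants, we are comparing the Koszul complex of $\bar v(z_1),\dots,\bar v(z_m)$ on $\sK^{(r)}[z_1,\dots,z_m]$ with the quotient by this sequence. In the given degree and Hodge weight, both are finite-dimensional for each $r$. For towers of finite-dimensional complexes the limit is exact, and a tower with acyclic limit has pro-zero homology. So tensoring with a fixed vector space does no harm, and it suffices to show that the sequence is regular on $\varprojlim_r\sK^{(r)}[z_1,\dots,z_m]$. For this we may ignore the differential of $\sK^{(r)}$.

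Divide $\bar v(z)$ by $(z-z_1)\cdots(z-z_m)$. The remainder is $\sum_{k\le m}c_k'z^{k-1}$, where $c_k'-c_k$ is a $\CC[z_1,\dots,z_m]$-linear combination of the $c_l$ with $l>m$. The substitution $c_k\mapsto c_k'$ for $k\le m$ is an automorphism of the tower of algebras. So we may replace $\bar v$ by $\sum_{k\le m}c_kz^{k-1}$. The limit is then a product of graded pieces of $\CC[c_1,\dots,c_m,z_1,\dots,z_m]$, indexed by the monomials in the other variables. Lemma \ref{lem:regular} gives the claim.

We obtain an algebra homomorphism $\Psi\colon\HH_*(\U)\to\dU(\fl)$. We also see that the homology of the middle term of \eqref{eq:zigzag}, in the limit, has Hodge weight equal to homological degree.

\emph{Step 3: generators.} Let $g\in\CC[z]$. Only the term of Hodge weight $0$ in \eqref{eq:res} contributes to $H_0$, so $\Psi(\mathsf F_i(g))=f_i\otimes g$.

The class $\mathsf F_i(g\theta)$ is represented by the 1-chain $g(y)\otimes y$. We have $\sigma(y)-y=v(y)u(y)$, where $u$ is $1$ plus terms of positive Hodge weight. So this chain lifts to the cycle
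\[
g(y)\otimes y+\sum_k\epsilon_k\,y^kg(y)u(y).
\]
The image of this cycle in the middle term of \eqref{eq:zigzag} is homologous to its component of Hodge weight $1$, which is $\sum_k\epsilon_k\,f_i\otimes z^kg$. This is also the image of the cycle $f_i\otimes g\,(\theta+\sum_k\epsilon_kz^k)$ in the fourth term. Hence $\Psi(\mathsf F_i(g\theta))=f_i\otimes g\theta$. The same argument applies to $\mathsf E_i$.

By \eqref{eq:HH0}, $\bub_{i,k}=[\mathsf E_i(z^k),\mathsf F_i(1)]$. Applying the derivation $\mathsf B$ gives $d\bub_{i,k}=[\mathsf E_i(d(z^k)),\mathsf F_i(1)]$. This proves the remaining two formulas.

\emph{Step 4: $\Psi$ is bijective.} For each $\xi$, the subalgebra of $\HH_*(R)$ generated by the $\mathsf F_i(g)$ maps onto $U(\n^-\otimes A)1_\xi$. By Proposition \ref{prop:size}, this subalgebra is all of $\HH_*(R)$ and the map is bijective. The same holds for $R'$. The algebra $\HH_*(Z)$ is free graded commutative on the $\bub_{i,k}$ and $d\bub_{i,k}$, so it maps bijectively to $U(\h\otimes A_+)1_\xi$. Proposition \ref{prop:triangular} and the PBW theorem finish the proof.
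\end{proof}

We use Theorem \ref{thm:formal} to identify the derived categories of $\cH$ and $\dU(\fl)$. The augmentation to $\dU(\g)$ factors through $H_0$, so $\LL$ corresponds to $\dU(\g)\otimes^L_\cH-$.

\section{Vanishing results}\label{sec:vanish}

Let $\mu$ be a dominant weight. We say that a 2-representation \emph{avoids $\mu$} if it has finitely many weights and every nonzero quotient of it has a weight $\xi\not\le\mu$. This property passes to quotients. For example, $\check\V(\la)$ and $\V(\la)$ avoid $\mu$ when $\la\not\le\mu$. We abbreviate $\sT_n^\mu(C(\C;M))$ to $\sT_n^\mu(\C;M)$, and omit $M$ when $M=\C$.

\begin{thm}\label{thm:vanish}
If $\C$ avoids $\mu$, then $\sT_*^\mu(\C;M)=0$ for every equivariant bimodule $M$ over $\C$.
\end{thm}

Let $(*_n)$ be the assertion that $\sT^\mu_m(\C;M)=0$ for all $m<n$ and all $\mu,\C,M$ as in the theorem. We prove it by induction on $n$. The assertion $(*_0)$ is trivial.

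\subsection{Reduction to cyclotomic quotients}

\begin{lem}\label{lem:devissage}
Assume $(*_n)$, and let $\C$ and $\D$ avoid $\mu$.
\begin{enumerate}
\item[(a)] The functor $\sT_n^\mu(\C;-)$ is right exact and commutes with direct sums.
\item[(b)] For equivariant bimodules $X$ and $Y$ we have $\sT_n^\mu(\C;X\otimes_\D Y)\cong\sT_n^\mu(\D;Y\otimes_\C X)$.
\item[(c)] If $\bar\C$ is a quotient of $\C$, then $\sT_n^\mu(\C;\bar\C)\cong\sT_n^\mu(\bar\C)$, and this is a quotient of $\sT_n^\mu(\C)$.
\item[(d)] If $\sT_n^\mu(\V(\nu))=0$ for all dominant $\nu\not\le\mu$, then $\sT_n^\mu(\C;M)=0$ for all $M$.
\end{enumerate}
All these maps preserve degree.
\end{lem}

\begin{proof}
Part (a) follows from the long exact sequence and the vanishing of $\sT^\mu_{n-1}$. For (b), apply $\sT^\mu_*$ to the module $W$ of Lemma \ref{lem:rotate}. This is unambiguous, because the two maps $\cH^{(2)}\to\cH$ give the same augmentation to $\dU(\g)$. By $(*_n)$, only the subquotient with $j=0$ of either filtration contributes to $\sT_n^\mu(W)$, and both sides of (b) equal $\sT^\mu_n(W)$. Part (c) follows from (a) and from (b) with $X=Y=\D=\bar\C$.

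For (d), first take $\C=\check\V(\nu)$ with $\nu\not\le\mu$. Bubbles placed in the rightmost region act on the equivariant bimodule $\check\V(\nu)$, and its quotient by those of positive degree is $\V(\nu)$. By (a), (c) and the hypothesis, the bubbles of positive degree act on $\sT_n^\mu(\check\V(\nu))$ with zero coinvariants. This space is nonnegatively graded, so it is zero.

If $M$ is any equivariant bimodule over $\check\V(\nu)$, each element of $M(1_\nu,1_\nu)$ defines a map to $M$ from a shift of the diagonal bimodule. The cokernel of the sum of these maps vanishes at $(1_\nu,1_\nu)$, so it is zero by \eqref{eq:adj}. Hence $\sT_n^\mu(\check\V(\nu);M)=0$ by (a).

For general $\C$ we use induction on the number of weights in which $M$ is nonzero. Suppose $M\ne0$. The morphisms of $\C$ which kill $M$ on both sides form an ideal, which is $\U$-stable by \eqref{eq:adj}. The quotient $\bar\C$ by this ideal has the same weights as $M$. So $M$ has a maximal weight $\nu$ with $\nu\not\le\mu$. For an object $c$ of weight $\nu$, the functor $u\mapsto uc$ from $\U1_\nu$ to $\bar\C$ factors through $\check\V(\nu)$. In particular $\nu$ is dominant.

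Given a homogeneous $x\in M(c,c')$ of weight $\nu$, define equivariant bimodules $X(a,u)=\bar\C(a,uc)$ and $Y(u,b)=\bar\C(uc',b)$. There is an equivariant map
\[
X\otimes_{\check\V(\nu)}Y\to M,\qquad f\otimes g\mapsto g\circ(1_u\cdot x)\circ f,
\]
whose image contains $x$. By (b) and the previous paragraph, $\sT_n^\mu(\C;-)$ kills its source. By (a), it kills the sum $M'$ of the images of all these maps. Since $M/M'$ has fewer weights than $M$, we are done.
\end{proof}

The trace of $\V(\nu)$ is generated by its highest weight vector, so $H_0(\LL C(\V(\nu)))=V(\nu)$. Thus part (d) proves $(*_1)$.

\subsection{Tensor product algebras}
Put $H^\la=\HH_*(R^\la)$. Let $T$ be Webster's algebra for a pair of dominant weights $(\la_1,\la_2)$, and let $\T$ be the 2-representation on its finitely generated graded projective modules. We use the following facts from \cite[\S\S4--5]{We1}; see also \cite{LW}.
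\begin{itemize}
\item The algebra $T$ is finite-dimensional and standardly stratified, with associated graded $R^{\la_1}\otimes R^{\la_2}$. In particular, the exact standardization functor $\mathbb S$ gives a semiorthogonal decomposition of its perfect derived category. The Grothendieck group of $\T$ is $V(\la_1)\otimes V(\la_2)$.
\item The functor $\F_i\mathbb S$ has a natural filtration with subquotients $\mathbb S(\F_i\boxtimes1)$ and $\mathbb S(1\boxtimes\F_i)$, up to shifts. The same holds for $\E_i$.
\item The algebra $T$ acts faithfully on the sum of the projective modules obtained from the highest weight object by applying the $\F_i$.
\end{itemize}

\begin{lem}\label{lem:tensor}
There is an isomorphism of graded $\fl$-modules $\HH_*(\T)\cong H^{\la_1}\otimes H^{\la_2}$.
\end{lem}

\begin{proof}
By (H2), $\mathbb S$ induces a linear isomorphism. By (H1), it commutes with $e_i$ and $f_i$.

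The bubble $\bub_{i,k}$ acts on each $R^{\la_a}$ and on $T$ by the central element $-\sum_ba_{ii_b}y_b^k$, where the sum is over the KLR strands and $i_b$ is the label of the $b$th strand. For $R^{\la_a}$ this is the bubble slide relation, and for $T$ it then follows from the third fact above. So the bimodule $\mathbb S$ intertwines $\bub_{i,k}$ with $\bub_{i,k}\otimes1+1\otimes\bub_{i,k}$. By (H1) and Theorem \ref{thm:formal}, the isomorphism commutes with $\h\otimes A$. This subalgebra and the $e_i,f_i$ generate $\fl$.
\end{proof}

\begin{lem}\label{lem:quotient}
Let $\nu=\la_2+w_0\la_1$ be dominant, and let $\nu\not\le\mu$. Then $\T$ avoids $\mu$. Moreover, $\T$ has a quotient $\bar\T$ which receives an equivariant Morita equivalence $\V(\nu)\to\bar\T$.
\end{lem}

\begin{proof}
Every constituent $V(\gamma)$ of $V(\la_1)\otimes V(\la_2)$ has $\gamma\ge\nu$. The Grothendieck group of a nonzero quotient of $\T$ is a nonzero quotient of this module. So every nonzero quotient of $\T$ has a weight $\ge\nu$, and $\T$ avoids $\mu$.

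The module $V(\nu)$ does occur in $V(\la_1)\otimes V(\la_2)$, because $V(\la_2)$ is the Cartan component of $V(\la_1)^*\otimes V(\nu)$. By Lemma \ref{lem:tensor}, $\sT_0^\nu(\T)\ne0$ in degree zero. By $(*_1)$, $\T$ does not avoid $\nu$. So it has a nonzero quotient $\bar\T$ with all weights $\le\nu$. We may assume that $\bar\T$ has no proper nonzero quotient. By the first paragraph, $\bar\T$ has a nonzero indecomposable object $P$ of weight $\nu$.

The rest is Rouquier's uniqueness argument \cite[\S5.1]{Ro1}. The functor $u\mapsto uP$ factors through $\check\V(\nu)$, where every word of weight $\nu$ is a sum of shifts of $1_\nu$. Hence the stable ideal generated by the radical of $\bar\T_\nu$ equals that radical in weight $\nu$. This ideal is proper, so it is zero. Thus $\End(P)=\CC$, and our functor factors through $\V(\nu)$. It is fully faithful by adjunction. It is a Morita equivalence because $1_P$ generates $\bar\T$ as a stable ideal.
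\end{proof}

\subsection{Large weights}
The \emph{depth} of a weight $\xi$ of $H^\la$ is the height of $\la-\xi$. The depth of a constituent is the depth of its highest weight.

\begin{lem}\label{lem:depth}
Assume $(*_n)$. For $m<n$ and any $d$, the constituents of $\HH_m(R^\la)$ in degree $d$ have depth bounded independently of $\la$.
\end{lem}

\begin{proof}
We use induction on $m$ and the spectral sequence \eqref{eq:ss} for $C(R^\la)$. The term $E^2_{0,m}$ is the part of $H^\la/\fl_+H^\la$ of homological degree $m$. By $(*_n)$, each of its constituents $V(\mu)$ with $\mu<\la$ is hit by a differential.

The source of such a differential is a subquotient of $\ext\fl_+\otimes\HH_{<m}(R^\la)$. Both factors are nonnegatively graded, and $\ext\fl_+$ is finite-dimensional in each degree. By induction, the constituents of $E^2_{0,m}$ therefore have bounded depth in each degree. Finally, $\HH_m(R^\la)$ is a subquotient of $U(\fl_+)\otimes\bigoplus_{m'\le m}E^2_{0,m'}$, and $U(\fl_+)$ is finite-dimensional in each degree.
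\end{proof}

Let $\Delta^\la$ be the $\fl$-module induced from the character $\la$ of $(\h\oplus\n^+)\otimes A$ on which $\n^+\otimes A$ and $\h\otimes A_+$ act by zero. There is a canonical map $\Delta^\la\to H^\la$. We call $\la$ \emph{large} if all $\langle h_i,\la\rangle$ are sufficiently large.

\begin{lem}\label{lem:verma}
Given $d$ and $D$, for large $\la$ the map $\Delta^\la\to H^\la$ is bijective in degrees $\le d$ and depths $\le D$.
\end{lem}

\begin{proof}
By Step 4 of Theorem \ref{thm:formal}, in weight $\la-\beta$ this is the map $\HH_*(R_\beta)\to\HH_*(R^\la_\beta)$. The kernel of $R_\beta\to R_\beta^\la$ lies in degrees at least $\min_i\langle h_i,\la\rangle$ minus a constant depending on $\beta$. Pass to a nonnegatively graded Morita equivalent algebra. For large $\la$, the two Hochschild complexes then agree in degrees $\le d$.
\end{proof}

\begin{prop}\label{prop:test}
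Assume $(*_n)$ with $n\ge1$. Fix a degree $d$ and dominant weights $\nu\not\le\mu$. If $\la_1$ is large and $\la_2=\nu-w_0\la_1$, then $\sT_n^\mu(\T)$ vanishes in degree $d$.
\end{prop}

\begin{proof}
By \eqref{eq:ss} and Lemma \ref{lem:tensor}, it suffices to show that the complex of $\g$-coinvariants
\begin{equation}\label{eq:ce}
\big(V(\mu)^*\otimes\ext\fl_+\otimes H^{\la_1}\otimes H^{\la_2}\big)_\g
\end{equation}
is exact in degree $d$ and for $m\le n$. Here $m$ is the grading of \eqref{eq:ss}, which the differential preserves.

Let $\nabla$ be the twist of $\Delta^{\la_1}$ by a lift of $w_0$. It is induced from the character $w_0\la_1$ of $(\h\oplus\n^-)\otimes A$, and it maps to $H^{\la_1}$. By the tensor identity, $\nabla\otimes\Delta^{\la_2}$ is induced from the character $\nu$ of $\h\otimes A$. Replace $H^{\la_1}\otimes H^{\la_2}$ by this module in \eqref{eq:ce}. By Shapiro's lemma, the homology becomes
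\[
\big(V(\mu)^*\otimes\CC_\nu\big)_\h\otimes\ext(\h\otimes A_+).
\]
This is zero, because $\nu$ is not a weight of $V(\mu)$. It remains to show that the replacement does not change the terms of \eqref{eq:ce} in our range.

The comparison map is a finite sum of maps
\begin{equation}\label{eq:compare}
(W\otimes\Delta_1\otimes\Delta_2)_\g\to(W\otimes H_1\otimes H_2)_\g .
\end{equation}
Here $W$ belongs to a finite list of finite-dimensional $\g$-modules which does not depend on $\la_1$. The module $H_a$ is a homogeneous piece of $H^{\la_a}$, of degree $\le d$ and homological degree $m_a$, with $m_1+m_2\le n$. The modules $\Delta_1$ and $\Delta_2$ are the corresponding pieces of $\nabla$ and $\Delta^{\la_2}$.

Since $n\ge1$, at least one of $m_1,m_2$ is less than $n$. By Lemma \ref{lem:depth}, the constituents of the corresponding $H_a$ have bounded depth. If $(W\otimes V(\gamma_1)\otimes V(\gamma_2))_\g\ne0$, then $-w_0\gamma_1-\gamma_2$ is a weight of $W$, so the depths of $\gamma_1$ and $\gamma_2$ differ by a bounded amount. Hence there is a $D$, independent of $\la_1$, such that constituents of $H_1$ or $H_2$ of depth $>D$ contribute nothing to \eqref{eq:compare}.

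As a $\g$-module, $\Delta_2$ has a finite filtration by Verma modules $M(\gamma_2)$ of bounded depth. Likewise $\Delta_1$ has a finite filtration by lowest weight Verma modules $M^-(w_0\gamma_1)$. Enlarge $D$ to bound these depths. For large $\la_1$, all the $\gamma_a$ are large dominant weights. The filtrations then split, because distinct dominant weights have distinct central characters and Verma modules have no self-extensions in category $\mathcal O$. Moreover, the generators of the Verma modules span all the singular vectors of depth $\le D$.

By Lemma \ref{lem:verma}, these Verma summands map onto the constituents of $H_a$ of depth $\le D$, with matching multiplicities. So \eqref{eq:compare} is a direct sum of surjections
\[
\big(W\otimes M^-(w_0\gamma_1)\otimes M(\gamma_2)\big)_\g\to\big(W\otimes V(\gamma_1)\otimes V(\gamma_2)\big)_\g .
\]
The source has dimension $\dim W_{-w_0\gamma_1-\gamma_2}$. For large $\gamma_2$ so does the target, by the Brauer--Klimyk formula. Hence \eqref{eq:compare} is bijective.
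\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanish}]
We have proved $(*_1)$. Assume $(*_n)$ with $n\ge1$, and fix dominant weights $\nu\not\le\mu$ and a degree $d$. Choose $\T$ as in Proposition \ref{prop:test}. By Lemmas \ref{lem:quotient} and \ref{lem:devissage}(c), the space $\sT_n^\mu(\V(\nu))$ is a quotient of $\sT_n^\mu(\T)$. So it vanishes in degree $d$. Since $d$ was arbitrary, $\sT_n^\mu(\V(\nu))=0$. Lemma \ref{lem:devissage}(d) now gives $(*_{n+1})$.
\end{proof}

\section{Derived trace decategorification results}\label{sec:results}

\begin{proof}[Proof of Theorem \ref{thmB}]
The complex $C(R^\la)\simeq C(\V(\la))$ satisfies (W1). Indeed, $R^\la$ is positive with Grothendieck group $V(\la)$, all its weights are $\le\la$, and its summand of weight $\la$ is $\CC$. If $\mu<\la$, then $\V(\la)$ avoids $\mu$, so (W2) holds by Theorem \ref{thm:vanish}. Now apply Proposition \ref{prop:weyl}.
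\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $\HH_n^{(p)}(R^\la)$ be the part of $\HH_n(R^\la)\cong H_n(\DD(\la))$ of Hodge weight $p$. It is stable under $\g[z]$, which has Hodge weight zero. The formula is Proposition \ref{prop:mac}.
\end{proof}

Write $R^\la_\xi$ for the summand of $R^\la$ of weight $\xi$. The next statement extends the description of the center in \cite[Theorem A]{BHLW} to all degrees.

\begin{cor}
For all $n$, the Hochschild cohomology $\HH^n(R^\la_\xi)$ is dual to the $\xi$-weight space of $H_n(\DD(\la))$, up to a grading shift which depends only on $\la$ and $\xi$.
\end{cor}

\begin{proof}
The algebra $R^\la_\xi$ has a homogeneous symmetrizing form \cite{SVV,We1}, which identifies its Hochschild cohomology with the shifted dual of its Hochschild homology.
\end{proof}

\begin{ex}
Let $\g=\mathfrak{sl}_2$ and $\la=2$, so that $R^\la_0=\CC[y]/(y^2)$. Its trace has basis $1,y$. For $k\ge1$, the groups $\HH_{2k-1}$ and $\HH_{2k}$ are one-dimensional, of degrees $2k-1$ and $2k+1$. In the usual Hodge decomposition for a commutative algebra, both have Hodge weight $k$. The resulting Euler characteristic is
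\[
1+q+\sum_{k\ge1}(q^{k+1}-q^{k-1})\,t^k=\frac{(1+q)(1-t)}{1-qt}.
\]
This is the constant term of $P_2(q,t)$, in agreement with Theorem \ref{thmC}.
\end{ex}

\begin{thebibliography}{HMSW}

\bibitem[BHLW]{BHLW} A.~Beliakova, K.~Habiro, A.~D.~Lauda and B.~Webster. Current algebras and categorified quantum groups. \emph{J. Lond. Math. Soc.} 95 (2017).

\bibitem[BHLZ]{BHLZ} A.~Beliakova, K.~Habiro, A.~D.~Lauda and M.~\v Zivkovi\'c. Trace decategorification of categorified quantum $\mathfrak{sl}_2$. \emph{Math. Ann.} 367 (2017).

\bibitem[BPW]{BPW} A.~Beliakova, K.~Putyra and S.~Wehrli. Quantum link homology via trace functor I. \emph{Invent. Math.} 215 (2019).

\bibitem[Br1]{Br1} J.~Brundan. On the definition of Kac--Moody 2-category. \emph{Math. Ann.} 364 (2016).

\bibitem[Br2]{Br2} J.~Brundan. Graded triangular bases. Preprint, 2023.

\bibitem[BKM]{BKM} J.~Brundan, A.~Kleshchev and P.~McNamara. Homological properties of finite-type Khovanov--Lauda--Rouquier algebras. \emph{Duke Math. J.} 163 (2014).

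\bibitem[CI]{CI} V.~Chari and B.~Ion. BGG reciprocity for current algebras. \emph{Compos. Math.} 151 (2015).

\bibitem[Dr]{Dr} V.~G.~Drinfeld. On almost cocommutative Hopf algebras. \emph{Leningrad Math. J.} 1 (1990).

\bibitem[FGT]{FGT} S.~Fishel, I.~Grojnowski and C.~Teleman. The strong Macdonald conjecture and Hodge theory on the loop Grassmannian. \emph{Ann. of Math.} 168 (2008).

\bibitem[Ga]{Ga} F.~Gavarini. The quantum duality principle. \emph{Ann. Inst. Fourier} 52 (2002).

\bibitem[GHW]{GHW} E.~Gorsky, M.~Hogancamp and P.~Wedrich. Derived traces of Soergel categories. \emph{Int. Math. Res. Not.} (2022).

\bibitem[GL]{GL} J.~Grlj and A.~D.~Lauda. Action of the Witt algebra on categorified quantum groups. Preprint, 2025.

\bibitem[HL]{HL} Q.~P.~Ho and P.~Li. Graded character sheaves, HOMFLY-PT homology, and Hilbert schemes of points on $\CC^2$. arXiv:2305.01306.

\bibitem[HMSW]{HMSW} J.~Hu, A.~Mathas, L.~Shi and B.~Webster. The center conjecture for cyclotomic Hecke algebras and cohomology of quiver varieties. arXiv:2610.25101.

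\bibitem[KK]{KK} S.-J.~Kang and M.~Kashiwara. Categorification of highest weight modules via Khovanov--Lauda--Rouquier algebras. \emph{Invent. Math.} 190 (2012).

\bibitem[KKM]{KKM} S.~Kato, A.~Khoroshkin and I.~Makedonskyi. Categorification of DAHA and Macdonald polynomials. arXiv:2103.10009.

\bibitem[Ke]{Ke} B.~Keller. Invariance and localization for cyclic homology of DG algebras. \emph{J. Pure Appl. Algebra} 123 (1998).

\bibitem[Kh]{Kh} A.~Khoroshkin. Highest weight categories and Macdonald polynomials. arXiv:1312.7053.

\bibitem[KL]{KL} M.~Khovanov and A.~D.~Lauda. A categorification of quantum $\mathfrak{sl}(n)$. \emph{Quantum Topol.} 1 (2010).

\bibitem[Kl]{Kl} A.~Kleshchev. Affine highest weight categories and affine quasihereditary algebras. \emph{Proc. Lond. Math. Soc.} 110 (2015).

\bibitem[Lo]{Lo} J.-L.~Loday. \emph{Cyclic homology}. Second edition, Springer, 1998.

\bibitem[LW]{LW} I.~Losev and B.~Webster. On uniqueness of tensor products of irreducible categorifications. \emph{Selecta Math.} 21 (2015).

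\bibitem[Mac]{Mac} I.~G.~Macdonald. Orthogonal polynomials associated with root systems. \emph{S\'em. Lothar. Combin.} 45 (2000/01).

\bibitem[Ro1]{Ro1} R.~Rouquier. 2-Kac--Moody algebras. arXiv:0812.5023.

\bibitem[Ro2]{Ro2} R.~Rouquier. Quiver Hecke algebras and 2-Lie algebras. \emph{Algebra Colloq.} 19 (2012).

\bibitem[SVV]{SVV} P.~Shan, M.~Varagnolo and E.~Vasserot. On the center of quiver Hecke algebras. \emph{Duke Math. J.} 166 (2017).

\bibitem[VV]{VV} M.~Varagnolo and E.~Vasserot. Canonical bases and KLR-algebras. \emph{J. Reine Angew. Math.} 659 (2011).

\bibitem[We1]{We1} B.~Webster. Knot invariants and higher representation theory. \emph{Mem. Amer. Math. Soc.} 250 (2017), no.~1191.

\bibitem[We2]{We2} B.~Webster. Unfurling Khovanov--Lauda--Rouquier algebras. arXiv:1603.06311.

\bibitem[We3]{We3} B.~Webster. Weighted Khovanov--Lauda--Rouquier algebras. \emph{Doc. Math.} 24 (2019).

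\end{thebibliography}

\end{document}
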